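\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{theorem}

\theorembodyfont{\rmfamily}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newenvironment{proof}{\noindent\textsl{Proof}: }{\hfill$\blacksquare$\par\medskip}

\newcommand{\eps}{\varepsilon}
\newcommand{\PNP}{\mathrm{P}=\mathrm{NP}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The approximability of optimal realizations of finite metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An \emph{optimal realization} of a metric $D$ on $n$ points is an edge-weighted
graph of least total length, possibly with auxiliary vertices, whose shortest
paths reproduce $D$. Finding one has been known to be NP-hard since 1988, and
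various decompositions and heuristics have been developed for the task. We
determine how close a polynomial-time algorithm can come to the optimal length,
assuming $\mathrm{P}\neq\mathrm{NP}$. The best possible ratio is $n^{1\pm o(1)}$.
This remains so if distances may be stretched by a fixed factor less than $2$,
while any fixed factor greater than $2$ permits the ratio $n^{1/2+o(1)}$. Our main
result is that, when a fixed stretch $t$ is allowed, the best possible ratio is
$n^{\Theta(1/t^2)}$. The upper bound improves quadratically, in the exponent, on
the ratio $n^{O(1/t)}$ given by light spanners. The lower bound shows that no
constant stretch makes a subpolynomial ratio possible.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The problem of explaining a table of distances by a network that is as short as
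possible goes back to Hakimi and Yau \cite{HY}. It arises in phylogenetics, in
circuit design and in internet tomography (see e.g.\ \cite{CGGS,HMS}). Let $D$ be
a metric on a set $X$ with $n\ge 2$ elements, and let $t\ge1$. A
\emph{$t$-realization} of $D$ is a finite connected graph $G$ with positive edge
lengths whose vertex set contains $X$ and whose shortest-path metric $D_G$
satisfies
\[
D(x,y)\le D_G(x,y)\le t\,D(x,y)\qquad\text{for all }x,y\in X.
\]
We call $t$ the \emph{stretch} and the vertices outside $X$ \emph{auxiliary}, and
we write $\ell(G)$ for the sum of all edge lengths. A \emph{realization} is a
$1$-realization. Every metric has a realization of least length
\cite{Dress,ISZ}. It is called \emph{optimal}, and we denote its length by
$\opt(D)$. For example, if all distances equal $1$, the only realization without
auxiliary vertices has length $\binom n2$, whereas a star with one auxiliary vertex
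has length $n/2$.

Alth\"ofer \cite{Alt} and Winkler \cite{Win} proved that computing $\opt(D)$ is
NP-hard. Much subsequent work has aimed at getting around this. Hertz and Varone
\cite{HV} break the problem into smaller ones at the cutpoints of $D$, and Dress,
Huber, Koolen, Moulton and Spillner \cite{DHKMS} use the theory of the tight span
to find these cutpoints in $O(n^3)$ time. The pieces that remain are treated by
heuristics \cite{Var,HMS}. This leaves the question of what any efficient method
can guarantee.

The best guarantees we know of come from the theory of spanners. The Steiner
shortest-path trees of Elkin and Solomon \cite{ES} yield a realization of length
$O(n\log n)\opt(D)$. The light spanners of Chechik and Wulff-Nilsen \cite{CW} yield
a $(2k-1)(1+\eps)$-realization of length $O_\eps(n^{1/k})\opt(D)$. Both bounds
compare the output with a minimum spanning tree. On the negative side, Feder et
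al.\ \cite{FMMOP} relate the problem of minimizing the \emph{number} of edges to
graph coloring. For the total length, we are not aware of any earlier result that
excludes even a constant ratio.

Here we give matching upper and lower bounds. A
\emph{$(t,\rho)$-approximation} is a deterministic polynomial-time algorithm that
computes, for every rational metric $D$, a $t$-realization of length at most
$\rho\cdot\opt(D)$. Note that the output is always compared with the best
\emph{exact} realization. Put
\[
a(t):=\inf\{a\ge 0:\text{there is a $(t,O(n^a))$-approximation}\}.
\]
We prove (Corollary~\ref{cor:main}) that, unless $\PNP$,
\[
a(t)=1\ \text{ for }t<2,\qquad a(t)\le\tfrac12\ \text{ for }t>2,
\qquad\text{and}\qquad a(t)=\Theta(1/t^2).
\]
In particular, $\opt(D)$ cannot be approximated within $n^{1-\eps}$, even if all
distances are $1$ or $2$. So no polynomial-time method, whether it uses
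decompositions or not, has a much better worst-case ratio than taking one tree for
each point. Our main algorithm is a
$(13k,O(k^2n^{1/k^2}\log^3n))$-approximation, and its output has no auxiliary
vertices. It reaches a polylogarithmic ratio at stretch $O(\sqrt{\log n})$, where
the spanner bound above requires nearly logarithmic stretch. We do not determine
the exact value of $a(t)$ for $t\ge2$.

The rest of the paper has three parts. Section~\ref{sec:nets} describes two ways
of discretizing a graph of which only the length is known. In
Section~\ref{sec:hard}, we construct the metrics that give the lower bounds.
Section~\ref{sec:alg} contains the algorithms. Earlier ideas that enter the proofs
are credited where they are used.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Nets and regions}
\label{sec:nets}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

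A short graph may have a huge number of vertices and edges. The two standard facts
in this section replace these by objects whose number is controlled by the length.
Throughout, we regard each edge of a connected edge-weighted graph $G$ as a real
interval of the corresponding length. We can thus speak of \emph{points} of $G$,
and we write $d$ for the distance between them. An \emph{$r$-net} of $G$ is a set
of points that has a member within distance $r$ of every point of $G$.

\begin{lemma}
\label{lem:net}
Let $r>0$. A set of points of $G$ with pairwise distances greater than $r$ has at
most $\max\{1,2\ell(G)/r\}$ elements, and $G$ has an $r$-net of at most this size.
\end{lemma}

\begin{proof}
If there are at least two points, the balls of radius $r/2$ around them are
disjoint, and each contains a path of length $r/2$. A maximal set of this kind is
an $r$-net.
\end{proof}

The second fact is a form of the region-growing argument of Leighton and Rao
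\cite{LR}.

\begin{lemma}
\label{lem:regions}
If $L:=\ell(G)\ge1$, then the vertex set of $G$ can be partitioned into
\emph{regions} of $d$-diameter at most $2$ such that at most $2L\ln(2L)$ edges join
different regions.
\end{lemma}

\begin{proof}
We remove the regions one at a time. Let $G'$ be the subgraph induced by the
remaining vertices, and pick a vertex $v$ of $G'$. Let $U(s)$ be the set of
vertices at distance at most $s$ from $v$ in $G'$, let $c(s)$ be the number of
edges of $G'$ with exactly one end in $U(s)$, and put $\vol(s):=\int_0^s c$. An
edge is counted by $c$ during an interval no longer than the edge. Hence $\vol(s)$
is at most the total length of the edges of $G'$ that meet $U(s)$.

We claim that $c(s)\le2\ln(2L)\vol(s)$ for some $s\in[0,1]$. This is clear if $c$
vanishes somewhere on $[0,1]$. Otherwise $\vol(1/2)\ge1/2$, and the claim follows
from
\[
\int_{1/2}^1\frac{c(s)}{\vol(s)}\,ds=\ln\frac{\vol(1)}{\vol(1/2)}\le\ln(2L).
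\]
Make $U(s)$ a region and delete it together with all incident edges. Each edge is
deleted only once, so the chosen values $\vol(s)$ add up to at most $L$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Metrics that are hard to realize}
\label{sec:hard}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our source of hardness is the theorem of Zuckerman \cite{Zuc}, building on
\cite{FK}: for every $\delta>0$, it is NP-hard to approximate the chromatic number
$\chi$ of a graph with $w$ vertices within $w^{1-\delta}$. So, unless $\PNP$, no
polynomial-time test distinguishes $\chi\le w^\delta$ from $\chi\ge w^{1-\delta}$.
Indeed, answering $w^{1-\delta}$ or $w$ according to the outcome of such a test
would approximate $\chi$ within $w^{1-\delta}$.

A realization must account for every \emph{pair} of points, so we need a variant in
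which independent sets cover pairs. As in related work on covering problems
\cite{CHHK}, we obtain it from a graph product. For a graph $H$ with vertex set $V$,
the \emph{lexicographic power} $H^k$ has vertex set $V^k$, and two distinct tuples
are adjacent if their entries at the first position where they differ are adjacent
in $H$. For a probability measure $\mu$ on $V$, let $\beta(H,\mu)$ be the largest
measure of an independent set. The first entries of an independent set of $H^k$
form an independent set of $H$, and fixing the first entry leaves an independent
set of $H^{k-1}$. By induction,
\begin{equation}
\label{eq:power}
\beta(H^k,\mu^k)\le\beta(H,\mu)^k.
\end{equation}

\begin{lemma}
\label{lem:gap}
Let $0<\eps<1/2$. Unless $\PNP$, no polynomial-time algorithm distinguishes the
following two cases for all graphs $H$ with a sufficiently large number $m$ of
vertices.
\begin{itemize}
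\item[(Y)] There is a family $\mathcal I$ of at most $m^\eps$ independent sets such
that every vertex, and every pair of non-adjacent vertices, lies in a member of
$\mathcal I$.
\item[(N)] There is a probability measure $\mu$ with $\beta(H,\mu)\le m^{\eps-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\delta:=\eps/4$ and $k:=\lceil6/\eps\rceil$. Given a graph $H_0$ with a large
number $w$ of vertices and chromatic number $\chi$, let $H:=H_0^k$, so that
$m=w^k$.

Suppose that $\chi\ge w^{1-\delta}$. The fractional chromatic number of $H_0$ is at
least $\chi/(1+\ln w)$ by \cite{Lov}. By linear programming duality, there is a
probability measure $\mu_0$ with
$\beta(H_0,\mu_0)\le(1+\ln w)/\chi\le w^{\eps-1}$. Now (N) follows from
(\ref{eq:power}).

Suppose that $\chi\le w^\delta$. Applying an optimal coloring of $H_0$ to each
entry gives a proper coloring $c$ of $H$ with $\chi^k$ colors. We put its color
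classes into $\mathcal I$. For non-adjacent $u\ne v$ that first differ at position
$i$, we also include
\[
\{u':c(u')=c(u),\ u'_i=u_i\}\ \cup\ \{v':c(v')=c(v),\ v'_i=v_i\}.
\]
This set is independent. Each of its two parts lies in a color class. Members $u'$
and $v'$ of different parts first differ either before position $i$, where their
entries have the same color, or at position $i$, where their entries are the
non-adjacent vertices $u_i$ and $v_i$. Finally,
$|\mathcal I|\le\chi^k+kw^2\chi^{2k}\le2kw^{2+\eps k/2}\le m^\eps$ for $w\ge2k$. So
(Y) holds.
\end{proof}

For stretch below $2$, this lemma can be applied directly.

\begin{theorem}
\label{thm:small}
Let $1\le t<2$ and $0\le a<1$. Unless $\PNP$, there is no
$(t,O(n^a))$-approximation, even for metrics whose non-zero values are $1$ and $2$.
\end{theorem}

\begin{proof}
Choose $0<\eps<(1-a)/4$, and let $H$ be a graph on a set $V$ of $m>1$ vertices. On
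$X:=\{0,1\}\times V$, give $(i,u)$ and $(i,v)$ distance $2$ if $u$ and $v$ are
adjacent, and give all other pairs of distinct points distance $1$.

In case (Y), take an auxiliary vertex for each $(I,I')\in\mathcal I^2$, and join it
to the points of $(\{0\}\times I)\cup(\{1\}\times I')$ by edges of length $1/2$.
Join one more auxiliary vertex to all of $X$ by edges of length $1$. This realizes
$D$, and so $\opt(D)\le3m^{1+2\eps}$.

In case (N), let $G$ be any $t$-realization. Put $r:=(2-t)/4$, and let $P$ be an
$r$-net as in Lemma~\ref{lem:net}. For $p\in P$, the set
$A_p:=\{x\in X:d(p,x)\le t/2+r\}$ has diameter at most $t+2r<2$. It therefore has
the form $(\{0\}\times I_p)\cup(\{1\}\times I'_p)$ with $I_p$ and $I'_p$
independent. By considering the midpoint of a shortest path from $(0,u)$ to
$(1,v)$, we see that the sets $I_p\times I'_p$ cover $V\times V$. Hence
$|P|\ge m^{2-2\eps}$, and $\ell(G)\ge\frac r2m^{2-2\eps}$.

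As $1+2\eps+a<2-2\eps$, the length of the output of a $(t,O(n^a))$-approximation
would distinguish the two cases for large $m$.
\end{proof}

These metrics are of no use for $t\ge2$, since a single star is then a
$t$-realization. One wrong identification only gains a bounded amount of distance,
which a large stretch can absorb. We therefore construct metrics for which the
errors of a short graph can be chained together. Fix a positive integer $t$, and
put
\[
K:=16t,\qquad \tau:=2tK=K^2/8,\qquad T:=K^2+1.
\]
Until the end of this section, implied constants may depend on $t$.

For every prime $\pi$ and odd $j\ge3$, Lazebnik and Ustimenko \cite{LU} give an
explicit $\pi$-regular bipartite graph with $2\pi^j$ vertices and girth at least
$j+5$. Given a graph $H$ on a set $V$ of $m>1$ vertices, take $j=2K^2-1$ and
$2m\le\pi\le4m$. Decompose the graph of \cite{LU} into perfect matchings, keep $2m$
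of them, and index these by $\{0,1\}\times V$. Call the resulting graph $\Gamma$
and its vertex set $X$. An edge in the matching $(i,u)$ has \emph{type} $i$ and
\emph{label} $u$. We have
\begin{equation}
\label{eq:size}
n=|X|=\Theta(m^{512t^2-1}),
\end{equation}
and $\Gamma$ has girth greater than $2T$.

A walk in $\Gamma$ is \emph{reduced} if any two consecutive edges are distinct. Two
vertices are joined by at most one reduced walk with at most $T$ edges, and such a
walk is a path. Two consecutive edges form a \emph{bad turn} if they have the same
type and their labels are adjacent in $H$. The \emph{cost} of a reduced walk $W$
with $|W|\ge1$ edges and $b(W)$ bad turns is
\[
|W|+K\,(1+b(W)).
\]
For $x\neq y$, let $D(x,y)$ be the minimum of $T$ and the costs of all reduced
walks from $x$ to $y$. If we concatenate two reduced walks and cancel edges at the
junction, at most one new turn appears. Hence $D$ satisfies the triangle
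inequality. It can be computed from $H$ in polynomial time.

\begin{lemma}
\label{lem:yes}
In case (Y), we have $\opt(D)=O(n\,m^{1+(2T+2)\eps}\log m)$.
\end{lemma}

\begin{proof}
Put $q:=|\mathcal I|$. Choose $I_{x,i}\in\mathcal I$ uniformly and independently
for all $x\in X$ and $i\in\{0,1\}$. Keep an edge $\{x,y\}$ of $\Gamma$ of type $i$
if its label lies in $I_{x,i}\cap I_{y,i}$. We call the resulting spanning subgraph
a \emph{sheet}. A sheet contains no bad turn.

Consider a path in $\Gamma$ with at most $T$ edges and no bad turn. At each of its
vertices, and for each type, the labels of the incident path edges of that type lie
in a common member of $\mathcal I$. So the path lies in a random sheet with
probability at least $q^{-(2T+2)}$. There are fewer than $n^2$ such paths with at
least one edge. By the union bound, there are $S:=\lceil2q^{2T+2}\ln n\rceil$ sheets
such that each of these paths lies in one of them.

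Form $G$ from $X$ and disjoint copies of these sheets, with edges of length $1$.
Join each $x\in X$ to each of its copies by an edge of length $K/2$, and to one
further auxiliary vertex by an edge of length $T/2$.

Cutting a reduced walk $W$ of cost less than $T$ at its bad turns leaves $1+b(W)$
paths, each contained in a sheet. Thus $D_G\le D$ on $X$. Conversely, consider a
path in $G$ that meets $X$ exactly in its ends $x\ne y$. Either it has length $T$,
or it runs through a single sheet and its length is the cost of a path from $x$ to
$y$ in $\Gamma$. In both cases its length is at least $D(x,y)$, and the triangle
inequality gives $D_G\ge D$ on $X$. Since $\Gamma$ has $nm$ edges, we have
$\ell(G)\le S(nm+nK/2)+nT/2$, as required.
\end{proof}

Now let $G$ be an arbitrary $t$-realization of $D$, and put $L:=\ell(G)$. A walk in
$\Gamma$ is \emph{alternating} if its edges have types $0,1,0,1,\dots$ in this
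order. Such a walk is reduced and has no bad turn. Although $G$ need not resemble
$\Gamma$, we can track the progress of an alternating walk inside $G$. The use of
high girth to force a route to follow a given path is familiar from lower bounds
for hopsets \cite{NS}.

\begin{lemma}
\label{lem:marks}
There is a set $M$ of at most $2(T+1)L\ln(2L)$ pairs $(p,v)$, called \emph{marks},
with the following properties.
\begin{itemize}
\item[(i)] For each mark $(p,v)$, $p$ is a point of $G$, $v\in X$, and
$d(p,v)\le2\tau$.
\item[(ii)] For each alternating walk $v_0,\dots,v_K$, there are marks
$(p_0,v_0),\dots,(p_K,v_K)$ with $\sum_{i=1}^Kd(p_{i-1},p_i)\le\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the regions of Lemma~\ref{lem:regions}. For each region $U$, let $\phi(U)$ be
an element of $X$ nearest to $U$ in $G$. Distinct elements of $X$ have distance
greater than $2$, so $\phi(U)=x$ whenever $x\in U\cap X$. For an edge $e$ joining
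different regions $U$ and $U'$, let $\Pi_e$ be the unique path in $\Gamma$ with at
most $T$ edges between $\phi(U)$ and $\phi(U')$, if there is one. It may consist of
a single vertex. Let $M$ consist of all $(p,v)$ such that $p$ is the midpoint of
such an edge $e$, $v$ is a vertex of $\Pi_e$, and $d(p,v)\le2\tau$. Then (i) and the
bound on $|M|$ hold.

For (ii), note that $D(v_0,v_i)\le2K$, and so $d(v_0,v_i)\le\tau$ for all $i$. Let
$\gamma$ be a shortest path from $v_0$ to $v_K$ in $G$. Let $U_0,\dots,U_s$ be the
sequence of regions that it visits, and let $e_1,\dots,e_s$ be the edges by which it
changes regions. Then $\phi(U_0)=v_0$ and $\phi(U_s)=v_K$, and so $s\geq1$. Every
vertex of $\gamma$ is within $\tau/2$ of $X$. Therefore
\[
D(v_0,\phi(U_j))\le d(v_0,\phi(U_j))\le\tau+2+\tau/2\le2\tau<T
\]
for all $j$. It follows that every $\phi(U_j)$ is at most $2\tau$ edges away from
$v_0$ in $\Gamma$. The vertices with this property induce a tree of diameter at most
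$4\tau\le T$, which contains $v_0,\dots,v_K$.

Hence all $\Pi_{e_j}$ exist, and together they form a walk from $v_0$ to $v_K$ in
this tree. Such a walk visits $v_0,\dots,v_K$, and the first visits occur in this
order. Let $p_i$ be the midpoint of the first edge $e_j$ with $v_i\in\Pi_{e_j}$. The
points $p_0,\dots,p_K$ occur in this order along $\gamma$, which gives the bound on
the sum. Finally, $d(p_i,v_i)\le d(p_i,v_0)+d(v_0,v_i)\le2\tau$, so each
$(p_i,v_i)$ is a mark.
\end{proof}

\begin{lemma}
\label{lem:no}
In case (N), every $t$-realization of $D$ has length
$\Omega(n\,m^{2-2\eps}/\log m)$.
\end{lemma}

\begin{proof}
Write $\beta:=\beta(H,\mu)\le m^{\eps-1}$. We show that $|M|\ge2n/(K\beta^2)$. This
gives $L\ln(2L)=\Omega(nm^{2-2\eps})$, and the claim then follows from
(\ref{eq:size}).

A \emph{segment} is an alternating walk with four edges. If its labels are
$u_1,\dots,u_4$, its \emph{weight} is $\mu(u_1)\cdots\mu(u_4)$. A segment is
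determined by its labels together with its first vertex, and also by its labels
together with its last vertex. Call a segment from $v$ to $v'$ \emph{fast} if there
are marks $(p,v)$ and $(p',v')$ with $d(p,p')\le K/2$. For each fast segment, fix
two such marks, and call them its \emph{start mark} and its \emph{end mark}.

An alternating walk with $K$ edges splits into $K/4$ segments. Since
$\tau/(K/4)=K/2$, one of them is fast by Lemma~\ref{lem:marks}(ii). Choose the walk
at random, with a uniform first vertex and independent labels of law $\mu$. Each
step follows a perfect matching, so every vertex of the walk is uniform and
independent of the subsequent labels. Thus each of the $K/4$ pieces equals a given
segment with probability $1/n$ times its weight. Consequently, the fast segments
have total weight at least $4n/K$.

Consider two fast segments, with labels $u_i$ and $u'_i$. They \emph{clash at the
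start} if they have the same start mark and $(u_1,u_2)$ is adjacent to
$(u'_1,u'_2)$ in $H^2$. They \emph{clash at the end} if they have the same end mark
and $(u_4,u_3)$ is adjacent to $(u'_4,u'_3)$ in $H^2$. Beginning with all fast
segments, repeatedly delete one that clashes with no remaining segment at the
start, or with no remaining segment at the end. Charge its weight to the
corresponding mark and side (start or end).

The segments charged to the same mark and side do not clash with one another there.
Their relevant pairs of labels thus form an independent set in $H^2$. By
(\ref{eq:power}), their total weight is at most $\beta^2$. So the total weight
deleted is at most $2|M|\beta^2$.

Suppose that $|M|<2n/(K\beta^2)$. Then some segments survive. Among them, we can
successively choose $\sigma_1,\dots,\sigma_K$ such that $\sigma_i$ and
$\sigma_{i+1}$ clash at the end for odd $i$ and at the start for even $i$. Traverse
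$\sigma_1$ forwards, $\sigma_2$ backwards, $\sigma_3$ forwards, and so on. This is a
walk in $\Gamma$, from $x$ to $y$ say. Consecutive segments share a mark, so
Lemma~\ref{lem:marks}(i) is needed only at the two ends of the walk, and we obtain
\begin{equation}
\label{eq:shortcut}
d(x,y)\le2\tau+K\cdot\frac K2+2\tau=K^2.
\end{equation}

On the other hand, consider a junction of two consecutive segments. By the
definition of $H^2$, there are two possibilities. Either the two edges at the
junction form a bad turn, or they coincide and, after cancelling them, the next two
edges form a bad turn. Carry out all these cancellations. Every segment keeps its
two middle edges, so the junctions do not interfere with each other. We obtain a
reduced walk from $x$ to $y$ with $K-1$ bad turns and between $2K$ and $4K\le T$
edges. Hence $x\ne y$, and the cost of this walk exceeds $K^2$. Every other reduced
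walk from $x$ to $y$ has more than $T$ edges. Therefore $D(x,y)>K^2$, which
contradicts (\ref{eq:shortcut}).
\end{proof}

\begin{theorem}
\label{thm:large}
Let $t$ be a positive integer. Unless $\PNP$, there is no
$(t,O(n^{1/(512t^2)}))$-approximation.
\end{theorem}

\begin{proof}
Put $a:=1/(512t^2)$, and choose $\eps>0$ with $(2T+4)\eps<a$. By (\ref{eq:size}), we
have $n^a=O(m^{1-a})$. In case (Y), such an algorithm returns a graph of length
$O(nm^{2-a+(2T+2)\eps}\log m)$ by Lemma~\ref{lem:yes}. For large $m$, this is less
than the lower bound of Lemma~\ref{lem:no} for case (N). Now apply
Lemma~\ref{lem:gap}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The algorithms for computing $t$-realizations}
\label{sec:alg}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

From now on, $D$ is an arbitrary rational metric on $X$, and we abbreviate $D(x,y)$
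to $xy$. We fix an optimal realization $G$ of $D$, with distance $d$. It is used
only in the analysis.

We begin with stretch $1$. The following is a direct consequence of the Steiner
shortest-path trees of \cite{ES}, and we include a proof for completeness.

\begin{prop}
\label{prop:exact}
There is a $(1,12n\lceil\log_2n\rceil)$-approximation.
\end{prop}

\begin{proof}
Walking around a spanning tree of $G$ shows that a minimum spanning tree of $(X,D)$
has length at most $2\opt(D)$. Walking around the latter tree gives an ordering of
$X$ in which the consecutive distances add up to at most $4\opt(D)$. Halving this
ordering repeatedly gives a binary tree of intervals, with leaf set $X$ and depth
$\lceil\log_2n\rceil$. Let $\lambda(J)$ be the sum of the consecutive distances
within the interval $J$. For fixed $z\in X$, put
\[
f(J):=\max\Big\{0,\ \min_{x\in J}zx-\lambda(J)/2\Big\}.
\]
Give the edge from $J$ to a child $J'$ the length $f(J')-f(J)$, which lies between
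$0$ and $3\lambda(J)/2$. The tree then has length at most
$12\lceil\log_2n\rceil\opt(D)$.

Two leaves $x,y$ with lowest common ancestor $J$ have distance $zx+zy-2f(J)$ in the
tree. This is $zx+zy$ if $f(J)=0$, and at least $\lambda(J)$ otherwise. So it is at
least $xy$, with equality for $y=z$. Glue the trees for all $z\in X$ along their
leaves, contract the edges of length $0$, and discard loops and redundant parallel
edges.
\end{proof}

The other two algorithms treat one scale of distances at a time. Let
$\emptyset\ne Y\subseteq X$ and $\Delta>0$. A \emph{$(\Delta,s)$-connector} for $Y$
is a graph with vertex set $Y$, in which each edge $\{x,y\}$ has length $xy$, such
that any $x,y\in Y$ with $xy\le\Delta$ are joined by a path of length at most
$s\Delta$.

\begin{lemma}
\label{lem:scales}
Let $s,\rho\ge1$, and let $h$ be a fixed positive integer. Suppose that, for all $Y$
and rational $\Delta$, a $(\Delta,s)$-connector of length at most
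$\rho\,(\Delta|Y|+\opt(D))$ can be computed in polynomial time. Then there is an
$(s(1+9/h),O(\rho\log n))$-approximation that uses no auxiliary vertices. The
implied constant depends only on $h$.
\end{lemma}

\begin{proof}
Let $R\le\opt(D)$ be the largest value of $D$. Put
$J:=\lceil\log_2(hn^2)\rceil$ and $r_j:=2^{-j}R$. Choose
$X_0\subseteq\dots\subseteq X_J$ such that each $X_j$ is a maximal subset of $X$
with pairwise distances greater than $r_j$, and put $X_{J+1}:=X$. By
Lemma~\ref{lem:net}, we have $r_j|X_j|\le2\opt(D)$ for $j\le J$. We take the
following edges, with lengths given by $D$.
\begin{itemize}
\item All pairs at distance at most $R/n^2$. Their total length is at most $R$.
\item For each $j\le J$, an edge from every point of $X_{j+1}\setminus X_j$ to a
nearest point of $X_j$. For each $j$, their total length is at most
$r_j|X_{j+1}|\le4\opt(D)$.
\item For each $j\le J$ and each integer $i$ with $h\le i<2h$, an
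$((i+5)r_j,s)$-connector for $X_j$. Each has length $O(\rho)\opt(D)$.
\end{itemize}
The total length is as claimed, and no distance is shortened.

Let $xy>R/n^2$. There is a $j\in\{0,\dots,J\}$ with $hr_j\le xy<2hr_j$. Put
$i:=\lfloor xy/r_j\rfloor$. Edges of the second kind lead from $x$ and $y$ to points
$x',y'\in X_j$, along paths of length at most $2r_j$ each. Thus
$x'y'\le(i+5)r_j$, and $x$ and $y$ are joined by a path of length at most
$4r_j+s(i+5)r_j\le s(1+9/h)\,xy$.
\end{proof}

We first use this to show that the number $2$ in Theorem~\ref{thm:small} cannot be
increased. At each scale, we apply the greedy rule that Kortsarz and Peleg
\cite{KP} introduced for $2$-spanners.

\begin{prop}
\label{prop:two}
For every fixed $t>2$, there is a $(t,O(\sqrt n\log^2n))$-approximation.
\end{prop}

\begin{proof}
Fix a rational $\delta>0$ with $2+4\delta<t$. Given $Y$ and $\Delta$, put
$\Delta':=(1+2\delta)\Delta$. A \emph{star} is a pair $(z,S)$ with $z\in Y$ and
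$S\subseteq\{x\in Y:xz\le\Delta'\}$. It costs $|S|$ and covers all pairs within $S$.
Suppose that a family of stars covers all pairs of $Y$ at distance at most $\Delta$.
Joining each $z$ to $S\setminus\{z\}$ then gives a $(\Delta,2+4\delta)$-connector
whose length is at most $\Delta'$ times the total cost.

Let $P$ be a $\delta\Delta$-net of $G$ as in Lemma~\ref{lem:net}. The sets
$A_p:=\{x\in Y:d(p,x)\le\Delta'/2\}$, $p\in P$, have diameter at most $\Delta'$, and
each pair to be covered lies in one of them. Select each $z\in Y$ independently with
probability $\theta:=n^{-1/2}$, and take the largest star at every selected point.
For each non-empty $A_p$ that contains no selected point, take a star $(z,A_p)$ with
$z\in A_p$. This is a cover, and its expected cost is at most
\[
\theta|Y|^2+\sum_{p\in P}|A_p|(1-\theta)^{|A_p|}\le\sqrt n\,(|Y|+|P|).
\]

The greedy algorithm for weighted set cover comes within a factor $1+\ln N$ of the
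optimum on a ground set of size $N$ \cite{Chv}. Here it runs in polynomial time: for
given $z$, maximizing the number of newly covered pairs per unit of cost is a
densest subgraph problem, which can be solved by network flows \cite{Gol}. So
Lemma~\ref{lem:scales} applies with $\rho=O(\sqrt n\log n)$ and sufficiently large
$h$.
\end{proof}

We now turn to the main algorithm. To connect $x$ and $y$, we move them in turn into
smaller and smaller subsets of $X$, in such a way that their distance hardly grows.
The next lemma provides one such step. The graph $G$ shows that few moves suffice,
by an argument that uses the bunches of Thorup and Zwick \cite{TZ}. The moves can
nevertheless be found without knowing $G$, because the requirement on them is a
separate set cover problem for each point. A similar reduction to set cover is used
for navigable graphs in \cite{Con,KPW}.

\begin{lemma}
\label{lem:step}
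Given $Y\subseteq X$, a rational $r>0$ and an integer $Q$ with $1\le Q\le n$, one
can compute in polynomial time a set $Y'\subseteq Y$ with $|Y'|\le|Y|/Q$ and sets
$Z(x)\subseteq Y$, $x\in Y$, such that the following hold.
\begin{itemize}
\item[(i)] For all $x,y\in Y$, either $y\in Z(x)$, or some $z\in Z(x)\cap Y'$
satisfies $zy\le xy+5r$.
\item[(ii)] $\sum_{x\in Y}|Z(x)|=O\big(Q\,(|Y|+\opt(D)/r)\log^2n\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $Y\neq\emptyset$. Choose a prime $\pi$ with $2n\le\pi\le4n$, and
put $c:=\lfloor\pi/(2Q)\rfloor$. Number the elements of $Y$ as $y_1,y_2,\dots$, and
consider the $\pi^2$ candidates
\[
Y'=\{y_i:(ai+b)\bmod\pi<c\},\qquad a,b\in\{0,\dots,\pi-1\}.
\]
For fixed $Y'$ and $x$, condition (i) is a set cover problem with ground set $Y$:
each $z\in Y$ covers itself and, if $z\in Y'$, also all $y$ with $zy\le xy+5r$. For
every candidate with $|Y'|\le|Y|/Q$, we solve these problems greedily, within a
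factor $1+\ln n$ of the optimum. We return a candidate that minimizes
$\sum_x|Z(x)|$. It remains to show that one of these candidates admits covers of
total size $O(Q(|Y|+\opt(D)/r)\log n)$.

Let $P$ be the union of $Y$ and an $r$-net of $G$, so that
$|P|=O(|Y|+\opt(D)/r)$. The \emph{bunch} of $p\in P$ is
\[
B(p):=\{x\in Y:d(p,x)<d(p,Y')\},
\]
where $d(p,\emptyset)=\infty$. For uniformly random $a$ and $b$, the events
$y_i\in Y'$ are pairwise independent. Their probability $\theta=c/\pi$ lies between
$1/(4Q)$ and $1/(2Q)$. Order $Y$ by distance from $p$. The $j$-th element can lie in
$B(p)$ only if none of the first $j$ elements lies in $Y'$, and by Chebyshev's
inequality this has probability at most $1/(\theta j)$. So the expected size of
$B(p)$ is at most $4Q(1+\ln n)$. A non-negative random variable exceeds twice its
mean with probability less than $1/2$. Hence some candidate satisfies both
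\begin{equation}
\label{eq:bunches}
|Y'|\le|Y|/Q\qquad\text{and}\qquad\sum_{p\in P}|B(p)|\le8Q(1+\ln n)|P|.
\end{equation}

Fix this candidate. Let $z(p)$ be an element of $Y'$ nearest to $p$, and put
\[
Z^*(x):=\{y\in Y:x\in B(y)\}\ \cup\ \{z(p):p\in P,\ x\in B(p)\}\ \cup\ \{z(x)\},
\]
where the last two sets are omitted if $Y'=\emptyset$. The sets $Z^*(x)$ have total
size at most $|Y|+2\sum_p|B(p)|$, which is small enough by (\ref{eq:bunches}).

To verify (i) for $Z^*$, let $x,y\in Y$. If $x\in B(y)$, then $y\in Z^*(x)$.
Otherwise $d(y,Y')\le xy$, and in particular $Y'\ne\emptyset$. Let
$\gamma:[0,xy]\to G$ be a shortest path from $x$ to $y$, parametrized by length. The
function
\[
g(s):=d(\gamma(s),Y')-s
\]
is continuous, and $g(xy)\le0$. If $g(0)\le3r$, then $z=z(x)$ satisfies
$zy\le xy+3r$. If not, there is an $s$ with $g(s)=3r$. Choose $p\in P$ within
distance $r$ of $\gamma(s)$. Then
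\[
d(p,x)\le s+r<s+2r\le d(p,Y')\le s+4r.
\]
Thus $x\in B(p)$, and $z:=z(p)$ lies in $Z^*(x)\cap Y'$. Going from $z$ via $p$ and
$\gamma(s)$ to $y$, we obtain $zy\le(s+4r)+r+(xy-s)=xy+5r$.
\end{proof}

For example, if all distances equal $1$ and $r\ge1/5$, then any single point $z$ can
serve as $Y'=Z(x)=\{z\}$ for all $x$. It takes the place of the auxiliary center of
the star from the introduction.

The algorithm \textsc{Connect} in Figure~\ref{fig:alg} applies
Lemma~\ref{lem:step} $k$ times. The set that remains is so small that the greedy
spanner of \cite{ADDJS} on it has only $O(|Y|)$ edges. This two-phase pattern of
thinning out and then applying an ordinary spanner also occurs in the work of
Ben-Levy and Parter \cite{BP}, where the underlying graph is part of the input.

\begin{figure}[t]
\begin{tabbing}
XXX\= XX\= XX\= \kill
{\large\textsc{Connect}($Y,\Delta,k$)}\\
\rule{13cm}{0.5pt}\\
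Input: \>\>\> a set $Y\subseteq X$, a number $\Delta>0$, an integer $k\ge1$\\
Output: \>\>\> a $(\Delta,12k)$-connector $(Y,F)$\\
\rule{13cm}{0.5pt}\\
1. \> Put $Q:=\lceil n^{1/k^2}\rceil$, $r:=\Delta/(10k)$, $Y_0:=Y$ and
      $F:=F':=\emptyset$.\\
2. \> \textbf{for} $i=0,\dots,k-1$ \textbf{do}\\
3. \>\> Apply Lemma~\ref{lem:step} to $Y_i$, $r$, $Q$, obtaining $Y_{i+1}$ and the
        sets $Z_i(x)$.\\
4. \>\> Add to $F$ all $\{x,z\}$ with $x\in Y_i$, $z\in Z_i(x)$ and
        $0<xz\le4\Delta$.\\
5. \> \textbf{for each} $\{x,y\}\subseteq Y_k$ with $0<xy\le2\Delta$ \textbf{do}\\
6. \>\> \textbf{if} $F'$ has no path from $x$ to $y$ with at most $2k-1$ edges,\\
7. \>\>\> \textbf{then} add $\{x,y\}$ to $F'$ and to $F$.\\
8. \> \textbf{return} $(Y,F)$.
\end{tabbing}
\caption{The main algorithm at a single scale.}
\label{fig:alg}
\end{figure}

\begin{theorem}
\label{thm:alg}
Given a metric $D$ on $n$ points and an integer $k\ge1$, one can compute a
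$13k$-realization of $D$ without auxiliary vertices whose length is
\[
O\big(k^2\,n^{1/k^2}\log^3n\big)\opt(D).
\]
The implied constant is absolute. The algorithm is deterministic, and its run time
is polynomial in $k$ and the size of the input.
\end{theorem}

\begin{proof}
We first check that \textsc{Connect} returns a $(\Delta,12k)$-connector. Let
$x_0,y_0\in Y$ with $x_0y_0\le\Delta$. We extend a walk from each of these points.
Suppose that, for some $i<k$, the walks have reached $x_i,y_i\in Y_i$ with
$x_iy_i\le\Delta+10ir$.

Apply Lemma~\ref{lem:step}(i) to $(x_i,y_i)$. If $y_i\in Z_i(x_i)$, we step from
$x_i$ to $y_i$ and stop. Otherwise we step to some
$x_{i+1}\in Z_i(x_i)\cap Y_{i+1}$ with $x_{i+1}y_i\le x_iy_i+5r$. Now apply (i) to
$(y_i,x_{i+1})$. Either we step from $y_i$ to $x_{i+1}\in Z_i(y_i)$ and stop, or we
step to some $y_{i+1}\in Z_i(y_i)\cap Y_{i+1}$ with
$x_{i+1}y_{i+1}\le\Delta+10(i+1)r$.

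The current ends of the two walks are always at distance at most
$\Delta+10kr=2\Delta$. So each step has length at most $4\Delta$, and it is either
trivial or an edge of $F$. If we have not stopped after $2k$ steps, then Lines 5--7
provide a path from $x_k$ to $y_k$ of length at most $(2k-1)2\Delta$. In all cases,
$x_0$ and $y_0$ are joined by a path of length at most $12k\Delta$.

Next we bound the length. The graph $(Y_k,F')$ has no cycle with at most $2k$ edges.
By the usual girth bound (see e.g.\ \cite{ADDJS}), it has $O(|Y_k|^{1+1/k})$ edges.
This is $O(|Y|)$, since $|Y_k|\le|Y|/Q^k\le|Y|n^{-1/k}$. Together with
Lemma~\ref{lem:step}(ii), this gives
\[
|F|=O\big(kQ\,(|Y|+k\opt(D)/\Delta)\log^2n\big).
\]
Every edge of $F$ has length at most $4\Delta$. Hence Lemma~\ref{lem:scales}
applies with $s=12k$, $\rho=O(k^2n^{1/k^2}\log^2n)$ and $h=108$, and it gives the
stated stretch and length. There are $O(\log n)$ calls of \textsc{Connect}, each of
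which applies Lemma~\ref{lem:step} $k$ times, so the run time is polynomial.
\end{proof}

For $k=\lceil\sqrt{\log_2n}\,\rceil$, we obtain stretch $O(\sqrt{\log n})$ and ratio
$O(\log^4n)$. For fixed stretch, our results combine as follows.

\begin{cor}
\label{cor:main}
Suppose that $\mathrm P\ne\mathrm{NP}$. Then $a(t)=1$ for $1\le t<2$, $a(t)\le1/2$
for $t>2$, and
\[
\frac1{2048\,t^2}\le a(t)\le\frac{676}{t^2}\qquad\text{for all }t\ge1.
\]
\end{cor}

\begin{proof}
The first two assertions follow from Theorem~\ref{thm:small} and
Propositions~\ref{prop:exact} and~\ref{prop:two}. For the lower bound, apply
Theorem~\ref{thm:large} to $\lceil t\rceil\le2t$. For the upper bound, use
Proposition~\ref{prop:exact} if $t<13$, and Theorem~\ref{thm:alg} with
$k=\lfloor t/13\rfloor\ge t/26$ otherwise.
\end{proof}

\end{document}
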